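\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=2.6em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
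\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\BC}{\mathcal{BC}}
\newcommand{\eps}{\varepsilon}

\title[Analyticity of morphisms between spaces of sections]
{On the Analyticity of Morphisms between Spaces of Sections over the Fargues--Fontaine Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study morphisms between the diamonds $\M_Z$ of sections of smooth
spaces $Z$ over the Fargues--Fontaine curve. Near a section along which
all slopes of the tangent bundle exceed $1$, we prove that every morphism
$\M_Z\to\M_{Z'}$ comes from a unique analytic map from $Z$ to $Z'$.
In this range the diamond determines its tangent space, and even the germ
of $Z$. The bound $1$ is sharp. We deduce that the Jacobian criterion of
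Fargues and Scholze cannot be strengthened to an implicit function theorem:
the cohomologically smooth diamond of maps of degree $d\ge1$ from the curve
to $\PP^1$ is nowhere locally isomorphic to a Banach--Colmez space.
When $Z$ and $Z'$ are quasi-projective, the morphisms in question are
moreover algebraic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Jacobian criterion and tangent spaces}
Let $C$ be a complete algebraically closed nonarchimedean field of
characteristic $p$, and let $X$ be the adic Fargues--Fontaine curve of $C$
over $\Qp$. A smooth morphism $Z\to X$ has a space of sections
\[
 \M_Z:\ S\longmapsto\Hom_X(X_S,Z),
\]
which is a $v$-sheaf over $\Spa C$. If $Z$ is the total space $\VV(\E)$
of a vector bundle, then $\M_Z$ is the Banach--Colmez space
$\BC(\E):S\mapsto H^0(X_S,\E)$. For a section $s:X\to Z$, put
\[
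 \N=s^*T_{Z/X}.
\]
Suppose that $Z$ is quasi-projective. The Jacobian criterion of Fargues
and Scholze \cite[Theorem~IV.4.2]{FS} says that $\M_Z$ is a locally spatial
diamond, and that it is cohomologically smooth near $s$ if the slopes of
$\N$ are positive. It is used to construct smooth charts for
$\mathrm{Bun}_G$, and it has been applied to infinite level moduli of
$p$-divisible groups and shtukas \cite{IW,HoweSmooth}.

The classical Jacobian criterion rests on the implicit function theorem,
which identifies a smooth space locally with its tangent space.
Fargues and Scholze expect $\M_Z$ to resemble $\BC(\N)$ infinitesimally.
They point out that they cannot prove a direct relation between the two,
and they use a deformation to the normal cone instead
\cite[\S~IV.4]{FS}. They do not state a precise conjecture. The most
direct form of the problem is the following.

\begin{question}\label{q:linear}
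If the slopes of $\N$ are positive, is a neighborhood of $s$ in $\M_Z$
isomorphic to a neighborhood of $0$ in $\BC(\N)$?
\end{question}

A more basic difficulty is that $\N$ is defined using $Z$. Perfectoid
algebras have no continuous derivations, and there is no general
definition of the tangent space of a diamond.

\begin{question}\label{q:tangent}
When does the diamond $\M_Z$ determine $\N$? When does a morphism of
diamonds $\M_Z\to\M_{Z'}$ have a derivative?
\end{question}

Howe observes in the introduction of \cite{HoweInscription} that the
spaces $\BC(\OO(1/h))$, $h\ge1$, are all isomorphic to the perfectoid open
disc. He therefore treats the tangent bundle as additional structure,
called an inscription, comparable to a smooth structure on a topological
manifold. How inscriptions reflect actual local geometry is asked in
\cite{HoweSunscreen}; Howe and Li study such questions on
$\mathbb C_p$-points by means of $\Qp$-Banach manifolds \cite{HoweLi}.

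The closest earlier rigidity results are the following. Seminormal rigid
spaces embed fully faithfully in diamonds over their base field, by
\cite[Theorem~8.2.3]{KL2}. Le Bras shows that \emph{$\Qp$-linear}
morphisms of Banach--Colmez spaces come from the curve \cite{LeBras}.
Berger determines the self-maps of a perfectoid disc that
\emph{commute} with a Lubin--Tate action \cite{Berger}. None of these
applies to arbitrary morphisms between spaces of sections.

\subsection{Automatic analyticity}
Our main result shows that no additional structure is needed once the
slopes exceed $1$. We write $(Z,s)$ for the germ of $Z$ along $s(X)$,
and $(\M_Z,s)$ for the germ of $\M_Z$ at the point $s$.

\begin{introtheorem}[= Theorem~\ref{thm:main}]\label{intro:main}
Let $Z$ and $Z'$ be smooth over $X$, with sections $s$ and $s'$.
If all slopes of $\N=s^*T_{Z/X}$ are greater than $1$, then
\[
 \Hom_X\bigl((Z,s),(Z',s')\bigr)\longrightarrow
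 \Hom_{\Spa C}\bigl((\M_Z,s),(\M_{Z'},s')\bigr)
\]
is bijective.
\end{introtheorem}

There is no hypothesis on the slopes of the target. In particular, every
morphism of germs $(\M_Z,s)\to(\M_{Z'},s')$ has a canonical derivative
$\N\to s'^*T_{Z'/X}$, and the chain rule holds. This answers
Question~\ref{q:tangent} for slopes greater than $1$. The isomorphism
$\BC(\OO(1))\simeq\BC(\OO(1/2))$ shows that slope $1$ cannot be allowed.

The heart of the proof concerns functions on $\M_Z$ with values in the
untilt at a classical point $y$. We show that near $s$ they factor through
evaluation at $y$. We parametrize $\BC(\N)$ by a polydisc in a perfectoid
torus, using a presentation of $\N$ by copies of $\OO(1)$. The relations
act by translations. Since $\Hom(\N,\OO(1))=0$, these translations move
every character of high level, so an almost invariant function is close to
a function of finite level. This is a variant of the toric computation
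\cite[Lemma~5.5]{ScholzeHodge} underlying geometric Sen theory
\cite{Pan,RC}, with translations in place of the Galois group.
Newton's method transports the estimate to $\M_Z$, with an error at a
much smaller scale. An iteration over scales, of the kind familiar from
elliptic regularity theory, then removes the error.

\subsection{Failure of the implicit function theorem}
Theorem~\ref{intro:main} turns Question~\ref{q:linear} into a question
about $Z$, whose answer is usually negative.

\begin{introtheorem}[= Theorem~\ref{thm:linear} and
Corollary~\ref{cor:grass}]\label{intro:linear}
Assume that all slopes of $\N$ are greater than $1$. Then $(\M_Z,s)$ is
isomorphic to the germ of a Banach--Colmez space if and only if
$(Z,s)\simeq(\VV(\N),0)$. If $Z$ is a Grassmannian of a vector bundle
$\E$, and $s$ is given by
\[
 0\longrightarrow\mathcal K\longrightarrow\E\longrightarrow
 \mathcal Q\longrightarrow0,
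\]
this holds exactly when the sequence splits. In particular, for $d\ge1$,
no nonempty open subset of the diamond of maps $X\to\PP^1$ of degree $d$
is isomorphic to an open subset of a Banach--Colmez space.
\end{introtheorem}

The last diamond is cohomologically smooth by the Jacobian criterion.
Thus Question~\ref{q:linear} has a negative answer, and \'etale
localization does not repair it (Remark~\ref{rem:etale}). We do not decide
which germs are linear when $\N$ has a slope at most $1$.

\subsection{Algebraicity and rigidity}
Positivity of $\N$ restricts the analytic maps that can occur.

\begin{introtheorem}[= Theorems~\ref{thm:algebraic}
and~\ref{thm:projective}]
Assume that all slopes of $\N$ are greater than $1$.
\begin{enumerate}
\item If $Z$ and $Z'$ come from smooth quasi-projective schemes over the
schematic curve, then every morphism $(\M_Z,s)\to(\M_{Z'},s')$ is induced
by a branch of an algebraic correspondence.
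\item If $Z$ and $Z'$ are the projectivizations of vector bundles of rank
two, then every isomorphism $(\M_Z,s)\simeq(\M_{Z'},s')$ is induced by a
unique isomorphism $Z\simeq Z'$.
\end{enumerate}
\end{introtheorem}

For example, each germ of an isomorphism between spaces of nonconstant
maps $X\to\PP^1$ is given by an element of $\PGL_2(\Qp)$.

\medskip
\noindent\textbf{Notation and conventions.}
We normalize the absolute value of $C$ so that
$p^{\mathbb Q}\subseteq|C^\times|$. The symbols $C'$, $C''$, $C_j$ denote
complete algebraically closed extensions of $C$. A \emph{test algebra}
is a perfectoid $C$-algebra $R$ with its spectral norm. We omit $R^+$ when
it plays no role. The \emph{bounded product} of test algebras $R_j$ is the
test algebra of bounded sequences in $\prod_jR_j$. Tuples carry the
maximum norm. Radii $\eps$ lie in $p^{\Z}$, and $\DD^n$ is the closed unit
polydisc. For a Banach $\Qp$-algebra $B$, we write $B\{z\}$ for the ring
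of power series that converge on some polydisc about $0$.

Smooth means locally \'etale over a relative polydisc, as in
\cite[Definition~IV.4.11]{FS}. The relative dimension of $Z$ along $s$ is
$n$, which we may assume positive. A morphism of germs is a pointed
morphism defined on an open neighborhood, up to shrinking.

\section*{Statement on the use of AI}
This paper, including its proofs, was written by an AI model.
It has not been refereed.

\section{Spaces of sections in coordinates}\label{sec:coordinates}

In this section, we describe $\M_Z$ near $s$ by a nonlinear Frobenius
equation. We then prove several estimates that are uniform in the test
algebra.

\subsection{Reminders on period rings}
Write $X=Y/\varphi^\Z$, and let $\varpi\in C$ be a pseudouniformizer.
For $r>0$, the Gauss norm on $W(R^\circ)[1/(p[\varpi])]$ is
\[
 \Bigl|\sum_i[a_i]p^i\Bigr|_r=\max_ip^{-i}\|a_i\|^r .
\]
For a compact interval $I\subset(0,\infty)$ with rational endpoints,
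$B_I(R)$ is the completion for $\|\cdot\|=\max_{r\in I}|\cdot|_r$.
The maximum is attained at an endpoint. The ring $B_I(C)$ defines an
affinoid open $Y_I\subset Y$.

Unless stated otherwise, $I=[r,pr]$ and $J=[r,r]$. The curve $X$ is
obtained by identifying the two ends of $Y_I$. We write
$\varphi:B_I(R)\to B_J(R)$ for restriction to the upper end followed by
Frobenius. We use the following standard facts; see \cite{FF},
\cite[\S\S~5--6]{KL1} and \cite[\S\S~II.1--II.2]{FS}.

\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P:dense} Finite sums $\sum[a_i]p^i$ are dense in $B_I(R)$.
Hence maps of test algebras induce maps of norm at most $1$, and the norm
on $B_I(R)$ is the supremum of the norms at all points $R\to C'$. For a
bounded product, it is the supremum over the factors.

\item\label{P:field} The ring $B_I(C')$ is a principal ideal domain, and
each Gauss norm is a multiplicative norm on it.

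\item\label{P:coh} Let $\E$ be a vector bundle of rank $n$ on $X$,
trivialized on $Y_I$, with gluing matrix $A\in\GL_n(B_J(C))$. Then
$R\Gamma(X_R,\E)$ is computed by
\[
 \varphi-A:B_I(R)^n\longrightarrow B_J(R)^n .
\]
We give $H^0(X_R,\E)$ the induced norm. For $\OO(1)$ we take $A=p$.
If the slopes of $\E$ are positive, then $H^1(X_R,\E)=0$ for all $R$.
Every class in $H^1(X_R,\OO)$ dies on an affinoid pro-\'etale cover of $R$
\cite[Proposition~II.2.5]{FS}.

\item\label{P:log} The map $x\mapsto\log[x]$ is an isomorphism
$1+R^{\circ\circ}\simeq H^0(X_R,\OO(1))$. It sends the Artin--Hasse
exponential of $a$ to $\sum_{i\in\Z}p^{-i}[a^{p^i}]$
\cite[Proposition~II.2.2]{FS}. Over any $C'$ we therefore have
\[
 \|\log[x]\|=\nu(|x-1|),\qquad
 \nu(\rho)=\max_{r'\in I,\ i\in\Z}p^i\rho^{r'p^i},
\]
and $\nu:[0,1)\to[0,\infty)$ is an increasing homeomorphism.

\item\label{P:point} A classical point $y\in Y$ gives an untilt $K$ of
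$C$, normalized by $|p|=p^{-1}$, and an untilt $R^\sharp$ of every $R$.
If $y\in Y_I$, evaluation $b\mapsto b(y)$ is a surjection
$B_I(R)\to R^\sharp$ of norm at most $1$. There is a section
$t=\log[\zeta]$ of $\OO(1)$, with $\zeta^\sharp=1$, whose zeros are simple
and form the $\varphi$-orbit of $y$.
\end{enumerate}

\subsection{Tubular coordinates}

\begin{lemma}\label{lem:tube}
For any compact interval $I$ with rational endpoints, there is an open
immersion $Y_I\times\DD^n\to Z\times_XY_I$ over $Y_I$ that carries the zero
section to $s$.
\end{lemma}

\begin{proof}
An \'etale map is locally an open immersion followed by a finite \'etale
map. Hence $Y_I$ has a finite covering by rational subsets $Y_\alpha$ such
that a neighborhood of $s(Y_\alpha)$ is open in a finite \'etale cover of a
relative polydisc over $Y_\alpha$, with $s$ lying over the zero section.
The ring $\OO(Y_\alpha)\{z\}$ is henselian along $(z)$. Thus $s$ extends to
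a section of this cover over a thinner polydisc. This gives coordinates
$z_\alpha$ on a tube around $s(Y_\alpha)$.

The bundle $\N$ is free on $Y_I$. After linear changes of coordinates, we
may assume $z_\beta=z_\alpha+O(z_\alpha^2)$ on overlaps. Replace each
$z_\alpha$ by $p^{-k}z_\alpha$. For large $k$, the unit tubes glue to an open
subspace $T$. Their transition maps differ from the identity by norm at
most $\delta$, where $\delta\to0$ as $k\to\infty$.

The \v Cech complex of $\OO_T$ is then that of $Y_I\times\DD^n$, with its
differential perturbed by an operator of norm at most $\delta$. The
unperturbed complex of Banach spaces is exact in positive degrees by Tate
acyclicity. The open mapping theorem and successive approximation give a
constant $c$ with the following property: for small $\delta$, every
$1$-cocycle $h$ of the perturbed complex bounds a cochain of norm at most
$c\|h\|$. Apply this to $(z_\alpha-z_\beta)$. We obtain a tuple $z$ of
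functions on $T$ with $\|z-z_\alpha\|\le c\delta<1$. After subtracting
$s^*z$, it defines the required isomorphism $T\simeq Y_I\times\DD^n$, since
it does so over each $Y_\alpha$.
\end{proof}

Fix such coordinates $z$ over an interval $I^+$ containing $I=[r,pr]$ in
its interior. Over the two ends of $Y_I$ they give two charts of the same
part of $Z$. The transition map is
\[
 \Phi(z)=Az+Q(z)\in B_J(C)\{z\}^n ,
\]
where $A$ is the gluing matrix of $\N$ and $Q$ has order at least two.
Put $L=\varphi-A$. For small $\eps$, the formula
\begin{equation}\label{eq:ball}
 U_\eps(R)=\{z\in B_I(R)^n:\ \|z\|\le\eps,\ Lz=Q(z)\}
\end{equation}
defines a subfunctor of $\M_Z$, in which $s$ is the point $0$.

Let $W_\eps\subset Z$ be the image of the tube $\{|z|\le\eps\}$ over $Y_I$.
By quasicompactness, the $W_\eps$ form a basis of open neighborhoods of
$s(X)$. Suppose that $(Z',s')$ has transition map $\Phi'$. Gluing along the
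ends of $Y_I$ identifies morphisms $(Z,s)\to(Z',s')$ with tuples $g$ of
elements of $B_I(C)\{z\}$ such that
\begin{equation}\label{eq:glue}
 g(0)=0,\qquad \varphi(g)\circ\Phi=\Phi'\circ g .
\end{equation}
Here $\varphi$ acts on coefficients.

\subsection{Uniform estimates}
The next three lemmas use bounded products. This is the standard
product-of-points argument in the theory of diamonds; see
\cite{ScholzeDiamonds,Gleason}.

\begin{lemma}\label{lem:basis}
Every $U_\eps$ contains an open neighborhood of $s$ in $\M_Z$, and every
open neighborhood of $s$ contains some $U_\eps$. For small $\eps$, each
element of $U_\eps(R)$ extends to an element of $B_{I^+}(R)^n$ of norm at
most $1$.
\end{lemma}

\begin{proof}
For $W\subset Z$ open, $\M_W$ is open in $\M_Z$, because $|X_S|\to|S|$ is
closed \cite[Proposition~II.1.21]{FS}. Over $Y_{I^+}$, the preimage of
$W_{\eps'}$ is covered by finitely many Frobenius translates of a tube.
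Given $\eps$, it therefore lies in $\{|z|\le\eps\}$ once $\eps'$ is small.
Thus $U_{\eps'/p}\subset\M_{W_{\eps'}}\subset U_\eps$. This proves the first
and last assertions.

Suppose that an open neighborhood $V$ of $s$ contains no $U_\eps$. Choose
points $z_j$ of $U_\eps$, defined on $S_j=\Spa(C_j,C_j^+)$, that do not
factor through $V$ and satisfy $\|z_j\|\to0$. Let $R$ be the bounded
product of the $C_j$, and put $S=\Spa(R,\prod_jC_j^+)$. Extend each $z_j$
by zero. The sum $z=\sum_jz_j$ converges in $B_I(R)^n$ and defines a map
$S\to U_\eps$. At a point of $S$ outside $\bigcup_jS_j$, every summand
vanishes, so this point maps into $V$. The complement of the preimage of
$V$ is thus covered by the open sets $S_j$. It is closed, hence
quasicompact, but it meets every $S_j$. This is impossible.
\end{proof}

Given a classical point $y$, a \emph{$\sharp$-function} on a $v$-sheaf
over $C$ is a morphism to the sheaf $R\mapsto R^\sharp$.

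\begin{lemma}\label{lem:continuity}
Let $\eps_0$ be small, and let $f$ be a $\sharp$-function on
$U=U_{\eps_0}$. Then
\[
 \omega(\eps)=\sup\bigl\{|f(x)-f(x')|:\
 C'/C,\ x,x'\in U(C'),\ \|x-x'\|\le\eps\bigr\}
\]
is finite, and tends to $0$ with $\eps$.
\end{lemma}

\begin{proof}
Let $x_j\in U(C_j)$ be any sequence, and let $R$ be the bounded product of
the $C_j$. We claim that some $x\in U(R)$ has components $x_j$.
By Lemma~\ref{lem:basis} and \ref{P:dense}, each coordinate of $x_j$ is a
finite sum $\sum_i[a_{ij}]p^i$ plus an error of norm at most $p^{-j}$, with
\[
 |a_{ij}|^{r'}\le p^i\qquad\text{for both endpoints $r'$ of $I^+$}.
\]
Hence $a_i=(a_{ij})_j$ lies in $R$. Since $I$ is interior to $I^+$, the
series $\sum_{i\in\Z}[a_i]p^i$ converges in $B_I(R)$. So does the sum of
the errors. This defines $x$, and the conditions in \eqref{eq:ball} can be
checked on components.

The ring $R^\sharp$ is the bounded product of the $C_j^\sharp$, and it
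contains $f(x)$. Thus $f$ is bounded along every sequence, and $\omega$ is
finite. Now suppose that $\|x_j-x'_j\|\to0$ while
$|f(x_j)-f(x'_j)|\ge c>0$. Then $f(x)-f(x')$ is a unit of $R^\sharp$.
However, $x-x'$ is the convergent sum of its components. Thus $x=x'$ at any
point of $\Spa R$ outside the factors. Such a point exists by
quasicompactness, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:open}
\leavevmode
\begin{enumerate}
\item If $\E$ has positive slopes and gluing matrix $A$, there is a
constant $c$ such that, for every $R$, each $h\in B_J(R)^n$ has a preimage
under $\varphi-A$ of norm at most $c\|h\|$.
\item If $0\to\OO^d\to\E'\to\E\to0$ is exact, there is a constant $c$ such
that, for every $C'$, each $h\in H^0(X_{C'},\E)$ lifts to a section of
$\E'$ of norm at most $c\|h\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) fails, scaling by powers of $p$ gives elements $h_j$ over test
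algebras $R_j$ such that $\|h_j\|\to0$ and every preimage of $h_j$ has norm
at least $j$. Over the bounded product $R$, the convergent sum
$h=\sum_jh_j$ has a preimage by \ref{P:coh}. Its components are bounded
preimages of the $h_j$, a contradiction.

For (2), argue in the same way with $R_j=C_j$. By \ref{P:coh}, the sum $h$
lifts over an affinoid pro-\'etale cover $R\to R'$. Each projection
$R\to C_j$ extends to $R'$, because $C_j$ is algebraically closed.
Specialization again gives bounded lifts.
\end{proof}

\section{Decompletion on a perfectoid polydisc}\label{sec:toric}

This section contains the linear estimate, Proposition~\ref{prop:test}.
Fix a classical point $y$, with $K$ and $t=\log[\zeta]$ as in
\ref{P:point}. Replace the absolute value of $C$ by a power so that
$|a^\sharp|=|a|$, and take $I=[2/3,2p/3]$. Then $y$ is the only zero of
$t$ on $Y_I$, and $t$ is a unit of $B_J(C)$. All constants below are
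independent of the extension $C'$.

\subsection{Almost invariant functions}
Over $C'$, let $P=\Spa R$ be the perfectoid polydisc
\[
 P=\{(x_0,\ldots,x_m):\ |x_i-1|\le p^{-1/2}\}.
\]
It is a group under multiplication. We write $\tau^*$ for translation by
$\tau\in P(C')$. Put $T^b=(x^b)^\sharp$ for $b\in\Z[1/p]^{m+1}$.
Since $(x_i-1)^\sharp\equiv T_i-1\pmod p$, the untilt of $P$ is the
preimage, in the perfectoid torus over $C'^\sharp$, of the rigid polydisc
\[
 D=\{|T_i-1|\le p^{-1/2}\};
\]
see \cite[Theorem~6.3]{ScholzePerf}. Put $\Sigma=(\Z[1/p]\cap[0,1))^{m+1}$.
Every $F\in R^\sharp$ has a unique expansion
\begin{equation}\label{eq:fourier}
 F=\sum_{b\in\Sigma}F_bT^b,\qquad F_b\in\OO(D),\quad F_b\to0,
 \qquad \|F\|\le\max_b\|F_b\|\le c_P\|F\| .
\end{equation}
Indeed, the expansion on the torus passes to rational localizations.
Over $C$, the constant $c_P$ exists because $R^\sharp$ is uniform. One
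constant works for all $C'$, because power-bounded elements of perfectoid
algebras almost commute with completed base change
\cite[Proposition~6.18]{ScholzePerf}. Let $F_{\le k}$ be the part of
\eqref{eq:fourier} with $b\in p^{-k}\Z^{m+1}$.

For a finite set $\mathcal T\subset P(C')$, put
\[
 \delta(F)=\max_{\tau\in\mathcal T}\|\tau^*F-F\| .
\]

\begin{lemma}\label{lem:decompletion}
Let $0<\gamma<1$, and choose $k\ge0$ with $\gamma^{1/p^k}>p^{-1/2}$.
Suppose that $\|\tau-1\|\le p^{-1}$ for all $\tau\in\mathcal T$, and that
\begin{equation}\label{eq:nondegenerate}
 \max_{\tau\in\mathcal T}|\tau^b-1|\ge\gamma
 \qquad\bigl(b\in\Z^{m+1}\setminus p\Z^{m+1}\bigr).
\end{equation}
Then $\|F-F_{\le k}\|\le p^{1/2}c_P\,\delta(F)$ for every $F\in R^\sharp$.
\end{lemma}

\begin{proof}
Let $b\in\Sigma$ have exact denominator $p^{k'}$ with $k'>k$. By
\eqref{eq:nondegenerate}, some $\tau\in\mathcal T$ satisfies
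$|\tau^b-1|\ge\gamma^{1/p^{k'}}>p^{-1/2}$. Put $\chi=(\tau^b)^\sharp$.
As $\chi-1\equiv(\tau^b-1)^\sharp\pmod p$, we have $|\chi-1|>p^{-1/2}$.
The coefficient of $T^b$ in $\tau^*F-F$ is
\[
 (\chi-1)F_b(T)+\chi\bigl(F_b(\tau^\sharp T)-F_b(T)\bigr).
\]
Multiplication by $\tau^\sharp$ moves points by at most $p^{-1}$, and $D$
has radius $p^{-1/2}$. The second term thus has norm at most
$p^{-1/2}\|F_b\|$, and the first term dominates. By \eqref{eq:fourier},
$p^{-1/2}\|F_b\|\le c_P\delta(F)$.
\end{proof}

\subsection{Test families}

\begin{proposition}\label{prop:test}
Assume that all slopes of $\N$ exceed $1$. There are positive integers
$m,a,\ell$ with the following property. Let $v\in H^0(X_{C'},\N)$ satisfy
$\|v\|\le p^{-a}$, and let $P=\Spa R$ be as above. Then there exist
$\Lambda\in H^0(X_R,\N)$, a finite set $\mathcal T\subset P(C')$ and a point
$q\in P(C')$ such that:
\begin{enumerate}
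\item $\|\Lambda\|\le1$, $\Lambda(1)=0$, $\Lambda(q)=v$, and
$\tau^*\Lambda=\Lambda$ for all $\tau\in\mathcal T$;
\item $|F(q)-F(1)|\le\max\{p^\ell\delta(F),\,p^{-1}\|F\|\}$ for all
$F\in R^\sharp$;
\item if $v(y)=0$, then $|F(q)-F(1)|\le p^\ell\delta(F)$ for all
$F\in R^\sharp$.
\end{enumerate}
\end{proposition}

\begin{proof}
A bundle on $X$ with nonnegative slopes is the quotient of a trivial bundle
by a subbundle $\OO(-1)^d$ \cite[Proposition~II.3.1]{FS}. Applying this to
$\N(-1)$, we fix an exact sequence
\begin{equation}\label{eq:presentation}
 0\longrightarrow\OO^d\xrightarrow{\ \rho\ }\OO(1)^m
 \xrightarrow{\ w\ }\N\longrightarrow0 .
\end{equation}
It is given by $\rho_1,\ldots,\rho_d\in H^0(X,\OO(1))^m$ and
$w_1,\ldots,w_m\in H^0(X,\N(-1))$. A vector $b\in\Qp^m$ defines a map
$\langle b,\cdot\rangle:\OO(1)^m\to\OO(1)$. If this map kills every
$\rho_j$, it factors through $\N$, and then $b=0$ since the slopes of $\N$
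exceed $1$. Equivalence of norms on $\Qp^m$ gives $c_1$ with
\begin{equation}\label{eq:norm}
 \|b\|\le c_1\max_{1\le j\le d}\|\langle b,\rho_j\rangle\|
 \qquad(b\in\Qp^m).
\end{equation}

Write $v=p^au$ with $\|u\|\le1$. We choose $a$ last; the constants before
it will not depend on $a$, $u$ or $C'$. By Lemma~\ref{lem:open}(2),
\[
 u=\sum_{i=1}^m\sigma_iw_i,\qquad
 \sigma\in H^0(X_{C'},\OO(1))^m,\quad\|\sigma\|\le c_2 .
\]
We add a generator $w_0$, a relation $\rho_0$ and a vector $\sigma^*$,
using a new coordinate with index $0$:
\[
 \begin{array}{llll}
 w_0=0,&\rho_0=(t,0),&\sigma^*=(0,\sigma),&\text{if }u(y)\ne0,\\[2pt]
 w_0=u/t,&\rho_0=(t,-\sigma),&\sigma^*=(t,0),&\text{if }u(y)=0.
 \end{array}
\]
Extend $\rho_1,\ldots,\rho_d$ by zero in the new coordinate. In both cases
$w_0$ is a section of $\N(-1)$. The map
$\lambda(\xi)=\sum_{i=0}^m\xi_iw_i$ kills $\rho_0,\ldots,\rho_d$ and sends
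$\sigma^*$ to $u$. The norms of $w_0$, $\rho_0$ and $\sigma^*$ are bounded by
a constant; for $w_0$ this follows from \ref{P:field}.
For $b=(b_0,b')\in\Qp^{m+1}$ we have
\[
 |b_0|\,\|t\|\le\max\{\|\langle b,\rho_0\rangle\|,\ c_2\|b'\|\}.
\]
Together with \eqref{eq:norm}, this gives $c_3$ with
\begin{equation}\label{eq:norm2}
 \|b\|\le c_3\max_{0\le j\le d}\|\langle b,\rho_j\rangle\|
 \qquad(b\in\Qp^{m+1}).
\end{equation}

Let $x$ be the universal point of $P$. It is defined over $C$, so
$\|\log[x]\|$ is bounded independently of $C'$. For an integer $a_1\ge0$,
define $\Lambda$, $\tau_j$ and $q^*$ by
\[
 \Lambda=p^{a_1}\lambda(\log[x]),\qquad
 \log[\tau_j]=p^{a_1}\rho_j,\qquad \log[q^*]=p^{a_1}\sigma^* .
\]
By \ref{P:log}, one choice of $a_1$ ensures $\|\Lambda\|\le1$,
$\|\tau_j-1\|\le p^{-1}$ and $\|q^*-1\|\le p^{-1}$ in all cases. Put
$\mathcal T=\{\tau_0,\ldots,\tau_d\}$. By \eqref{eq:norm2}, condition
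\eqref{eq:nondegenerate} holds with $\gamma=\nu^{-1}(p^{-a_1}/c_3)$.
Take $k$ as in Lemma~\ref{lem:decompletion}, and take $\ell$ with
$p^\ell\ge p^{1/2}c_P$. Then
\begin{equation}\label{eq:truncation}
 \|F-F_{\le k}\|\le p^\ell\delta(F).
\end{equation}

Finally put $a=2a_1+k+\ell$ and $q=(q^*)^{p^{k+\ell}}$. Then
$\Lambda(q)=p^a\lambda(\sigma^*)=v$, and (1) holds. For
$b\in p^{-k}\Z^{m+1}$, the value $T^b(q)$ is the $p^\ell$-th power of an
element congruent to $1$ modulo $p$. Hence $|T^b(q)-1|\le p^{-\ell-1}$.
This applies in particular to the coordinates $T_i$, so
\[
 |F_{\le k}(q)-F_{\le k}(1)|\le p^{1/2}p^{-\ell-1}c_P\|F\|
 \le p^{-1}\|F\| .
\]
With \eqref{eq:truncation}, this proves (2). If $v(y)=0$, then
$q^*=(\zeta^{p^{a_1}},1,\ldots,1)$. Since $\zeta^\sharp=1$, we get $T^b(q)=1$
for all $b\in p^{-k}\Z^{m+1}$. Thus $F_{\le k}(q)=F_{\le k}(1)$, which
proves (3).
\end{proof}

\section{Automatic analyticity}\label{sec:analytic}

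In this section we prove Theorem~\ref{intro:main}. All slopes of $\N$ are
assumed to exceed $1$. The main step is the following statement.

\begin{theorem}\label{thm:sharp}
Let $y$ be a classical point, and let $f$ be a $\sharp$-function on a
neighborhood of $s$ in $\M_Z$. There is an analytic function $g$ on a
neighborhood of $s(y)$ in the fibre $Z_y$ such that $f(x)=g(x(y))$ on a
neighborhood of $s$.
\end{theorem}

The statement does not involve coordinates. Until the end of its proof we
use the normalization and the interval of Section~\ref{sec:toric}, and the
integers $a,\ell$ of Proposition~\ref{prop:test}.

\subsection{Comparison with the linear equation}
For $z,z'\in B_I(R)^n$, write $z\sim_\eps z'$ if $\|z-z'\|\le\eps$ and
$z(y)=z'(y)$. This is an equivalence relation.

\begin{lemma}\label{lem:newton}
Let $0<\eta<1$. If $\eps_0$ is small enough, then $U=U_{\eps_0}$ has the
following properties for all $R$, all $x\in U(R)$ and all $\eps\le\eps_0$.
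\begin{enumerate}
\item If $x'\in U(R)$ and $\|x'-x\|\le\eps$, there is $v\in H^0(X_R,\N)$
with $\|v\|\le\eps$ and $x'\sim_{\eta\eps}x+v$.
\item If $v\in H^0(X_R,\N)$ and $\|v\|\le\eps$, there is $x'\in U(R)$ with
$x'\sim_{\eta\eps}x+v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $L(tw)=pt(\varphi-p^{-1}A)w$. The matrix $p^{-1}A$ is the gluing
matrix of $\N(-1)$, whose slopes are positive, and $t$ is a unit of
$B_J(C)$. By Lemma~\ref{lem:open}(1), there is $c_0$ such that every
$h\in B_J(R)^n$ can be written as
\begin{equation}\label{eq:solve}
 h=Le,\qquad e(y)=0,\qquad\|e\|\le c_0\|h\| .
\end{equation}
Choose $\eps_0$ so that $Q$ has Lipschitz constant at most $\eta/c_0$ on the
ball of radius $\eps_0$, over every $R$.

For (1), apply \eqref{eq:solve} to $h=L(x'-x)=Q(x')-Q(x)$, and put
$v=x'-x-e$. For (2), put $z_0=x+v$ and $z_{i+1}=z_i+e_i$, where $e_i$ solves
\eqref{eq:solve} for $h_i=Q(z_i)-Lz_i$. Then $h_0=Q(x+v)-Q(x)$ and
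$h_{i+1}=Q(z_{i+1})-Q(z_i)$. Hence $\|e_i\|\le\eta^{i+1}\eps$, and
$x'=\lim z_i$ has the required properties.
\end{proof}

We now fix the constants, in this order. Put
\[
 \kappa=\frac1{(\ell+1)p^{\ell+1}} .
\]
Choose an integer $n_0$ with
\begin{equation}\label{eq:nzero}
 (n_0-1)\kappa>\max\{2,\ell\},
\end{equation}
and put $\eta=p^{-an_0}$. Then choose $\eps_0$ so small that $f$ is defined
on $U=U_{\eps_0}$ and Lemmas~\ref{lem:continuity} and~\ref{lem:newton}
apply. Let $\omega$ be as in Lemma~\ref{lem:continuity}. Let
$\omega_y(\eps)\le\omega(\eps)$ be the same supremum, taken only over pairs
with $x\sim_\eps x'$.

\begin{lemma}\label{lem:scale}
For $\eps\le\eps_0$,
\begin{equation}\label{eq:fibre}
 \omega_y(p^{-a}\eps)\le p^\ell\omega_y(\eta\eps).
\end{equation}
If $\omega(\eps)>0$ and $\beta=\omega(\eta\eps)/\omega(\eps)$, then for every
$j\ge0$,
\begin{equation}\label{eq:total}
 \Bigl(\frac{\omega(p^{-a}\eps)}{\omega(\eps)}\Bigr)^{p^j}
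 \le\max\Bigl\{p^{-1},\ \max_{0\le i\le j}p^{\ell+i-j}\beta^{p^i}\Bigr\}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\eps=p^{-k}$. Let $x_0,x_1\in U(C')$ satisfy
$\|x_1-x_0\|\le p^{-a}\eps$. Lemma~\ref{lem:newton}(1) gives $v$ with
$\|v\|\le p^{-a}\eps$ and $x_1\sim_{\eta\eps}x_0+v$. Apply
Proposition~\ref{prop:test} to $p^{-k}v$, obtaining $R$, $\Lambda$,
$\mathcal T$ and $q$. Lemma~\ref{lem:newton}(2) gives $x\in U(R)$ with
$x\sim_{\eta\eps}x_0+p^k\Lambda$. Consequently
\begin{equation}\label{eq:family}
 \tau^*x\sim_{\eta\eps}x\quad(\tau\in\mathcal T),\qquad
 x|_1\sim_{\eta\eps}x_0,\qquad x|_q\sim_{\eta\eps}x_1 .
\end{equation}
All specializations of $x$ lie in the ball $U'\subset U_{C'}$ of radius
$\eps$ about $x_0$.

Let $h$ be a $\sharp$-function on $U'$. Let $\Delta(h)$ be the supremum of
$|h(x')-h(x'')|$ over all field-valued points $x'\sim_{\eta\eps}x''$ of $U'$.
Put $F=h(x)\in R^\sharp$. By \eqref{eq:family}, each of $\delta(F)$,
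$|F(1)-h(x_0)|$ and $|F(q)-h(x_1)|$ is at most $\Delta(h)$.
Proposition~\ref{prop:test} gives
\begin{equation}\label{eq:transfer}
 |h(x_1)-h(x_0)|\le\max\Bigl\{p^\ell\Delta(h),\ p^{-1}\sup_{U'}|h|\Bigr\}.
\end{equation}
If $x_0(y)=x_1(y)$, then $v(y)=0$ and the second term can be omitted.
Taking $h=f$ proves \eqref{eq:fibre}.

Next take $h=(f-f(x_0))^{p^j}$. Then $\sup_{U'}|h|\le\omega(\eps)^{p^j}$.
If $1\le e\le p^j$ has $p$-adic valuation $i$, then
$\bigl|\binom{p^j}{e}\bigr|=p^{i-j}$ and $e\ge p^i$. The binomial formula
therefore gives
\[
 \Delta(h)\le\omega(\eps)^{p^j}\max_{0\le i\le j}p^{i-j}\beta^{p^i}.
\]
Substitute in \eqref{eq:transfer} and take the supremum over $x_0,x_1$.
\end{proof}

\subsection{Decay of the oscillation}
Inequality \eqref{eq:fibre} loses a factor $p^\ell$ at each use. To iterate
it we need a H\"older estimate whose exponent does not depend on $\eta$.
The powers in \eqref{eq:total} provide one. Put $\eps_i=p^{-ai}\eps_0$, so
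that $\eta\eps_i=\eps_{i+n_0}$.

\begin{lemma}\label{lem:holder}
For all sufficiently large $i$, we have
$\omega(\eps_i)\le p^{-\kappa i}\omega(\eps_0)$.
\end{lemma}

\begin{proof}
We may assume that $\omega(\eps_i)>0$ for all $i$. Put
\[
 d_i=\log_p\frac{\omega(\eps_i)}{\omega(\eps_{i+1})}\ge0,\qquad
 D_i=d_i+\cdots+d_{i+n_0-1}.
\]
By Lemma~\ref{lem:continuity}, $\sum_id_i=\infty$. We claim that
\begin{equation}\label{eq:increment}
 d_i\ge\kappa\min\{1,D_i\}.
\end{equation}
We may assume $D_i>0$. Let $j$ be the least integer with $j\ge\ell+1$ and
$D_ip^{j-\ell}\ge\ell+1$. Apply \eqref{eq:total} with $\eps=\eps_i$ and
$\beta=p^{-D_i}$. A term $p^{\ell+i'-j}\beta^{p^{i'}}$ with $i'<j-\ell$ is at
most $p^{-1}$, since $\beta\le1$. The same holds for $j-\ell\le i'\le j$,
since then $\beta^{p^{i'}}\le p^{-\ell-1}$. Thus $d_i\ge p^{-j}$.
By minimality, either $j=\ell+1$ or $p^j<(\ell+1)p^{\ell+1}/D_i$.
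This proves \eqref{eq:increment}.

Suppose that $d_i<\kappa$ for some $i$. Then \eqref{eq:increment} gives
$D_i\le d_i/\kappa$. By \eqref{eq:nzero}, some $i'$ with $i<i'<i+n_0$
satisfies
\[
 d_{i'}\le\frac{D_i}{n_0-1}\le\frac{d_i}2,\qquad
 d_i+\cdots+d_{i'-1}\le\frac{d_i}\kappa .
\]
Repeating the argument from $i'$ onwards yields
$\sum_{e\ge i}d_e\le2d_i/\kappa<\infty$, a contradiction. Hence
$d_i\ge\kappa$ for every $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Inequality \eqref{eq:fibre} reads
$\omega_y(\eps_{i+1})\le p^\ell\omega_y(\eps_{i+n_0})$. Iterate it $k$ times
and apply Lemma~\ref{lem:holder}. For large $k$ we get
\[
 \omega_y(\eps_1)\le p^{k\ell}\,\omega(\eps_{1+k(n_0-1)})
 \le p^{k(\ell-(n_0-1)\kappa)}\omega(\eps_0).
\]
By \eqref{eq:nzero}, it follows that $\omega_y(\eps_1)=0$. Thus
\begin{equation}\label{eq:constant}
 f(x)=f(x')\quad\text{whenever }x,x'\in U_{\eps_1}(C')
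 \text{ and }x(y)=x'(y).
\end{equation}

Choose an affinoid perfectoid pro-\'etale cover $\Spa R^\sharp\to\DD^n_K$,
and let $u\in(R^\sharp)^n$ be the coordinates. By \ref{P:point} and
\eqref{eq:solve}, there is $v\in H^0(X_R,\N)$ with $v(y)=u$. For large $k$,
Lemma~\ref{lem:newton}(2) gives $x\in U_{\eps_1}(R)$ with $x(y)=p^ku$.
By \eqref{eq:constant}, the two pullbacks of $f(x)$ to the self-product of
the cover agree at all geometric points. Hence $f(x)$ descends to a section
of the completed structure sheaf on the pro-\'etale site of $\DD^n_K$.
On a smooth rigid space, such a section is an analytic function
\cite[Theorem~8.2.3]{KL2}. Write it as $g(p^ku)$.

Let $\eps\le\min\{\eps_1,p^{-k}\}$ and $x'\in U_\eps(C')$. The point
$p^{-k}x'(y)$ of the polydisc lifts to the cover. By \eqref{eq:constant}
again, $f(x')=g(x'(y))$. Equality of $\sharp$-functions can be checked on
such points, and Lemma~\ref{lem:basis} finishes the proof.
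\end{proof}

\subsection{From the fibres to the curve}
From now on $I=[r,pr]$ is arbitrary. We first construct enough
$C$-points of $\M_Z$ to detect power series.

\begin{lemma}\label{lem:family}
There are variables $u=(u_1,\ldots,u_e)$ and series
$\mathbf z\in B_I(C)\{u\}^n$ and $\mathbf u\in B_I(C)\{z\}^e$, without
constant terms, such that
\[
 L\mathbf z=Q(\mathbf z),\qquad \mathbf z(\mathbf u(z))=z .
\]
In particular, for each $\eps$, we have $\mathbf z(u)\in U_\eps(C)$ for all
sufficiently small $u\in\Zp^e$. A series in $B_I(C)\{z\}$ or $B_J(C)\{z\}$
that vanishes on some $U_\eps(C)$ is zero.
\end{lemma}

\begin{proof}
By \eqref{eq:presentation}, $\N$ is generated by global sections
$v_1,\ldots,v_e$. Let $L$ act on coefficients in $B_I(C)\langle u\rangle^n$.
The bound of Lemma~\ref{lem:open}(1) persists, coefficient by coefficient.
For large $k$, the iteration in the proof of Lemma~\ref{lem:newton}(2),
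started at $p^k\sum_iu_iv_i$, therefore converges to a solution $\mathbf z$.
All corrections can be taken of order at least two in $u$. The linear part
of $\mathbf z$ is then a surjection $B_I(C)^e\to B_I(C)^n$. Choose a linear
section. The inverse function theorem for convergent power series gives
$\mathbf u$.

If $g$ vanishes on $U_\eps(C)$, then $g\circ\mathbf z$ vanishes near $0$ in
$\Zp^e$. Thus $g\circ\mathbf z=0$, and
$g=g\circ\mathbf z\circ\mathbf u=0$.
\end{proof}

\begin{proposition}\label{prop:period}
Let $F$ be a morphism from a neighborhood of $s$ in $\M_Z$ to the sheaf
$R\mapsto B_I(R)$. There is a unique $g\in B_I(C)\{z\}$ such that
$F(z)=g(z)$ on some $U_\eps$.
\end{proposition}

\begin{proof}
Uniqueness is part of Lemma~\ref{lem:family}. For $\rho\in\{r,pr\}$, let
$K_\rho$ be a completed algebraic closure of the fraction field of $B_I(C)$,
for the absolute value $|\cdot|_\rho$. Its tilt $C_\rho$ is an extension of
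$C$. The untilt $K_\rho$ defines a classical point $y_\rho$ over $C_\rho$,
and evaluation at $y_\rho$ extends the inclusion $B_I(C)\subset K_\rho$.
The map
\begin{equation}\label{eq:gauss}
 B_I(C)\longrightarrow K_r\times K_{pr}
\end{equation}
is isometric, so its image is closed.

Slopes are unchanged by extending $C$. Theorem~\ref{thm:sharp} over
$C_\rho$ gives $g_\rho\in K_\rho\{z\}$ and $\eps$ such that
\begin{equation}\label{eq:atgauss}
 F(z)(y_\rho)=g_\rho(z(y_\rho))
 \qquad\bigl(C''/C_\rho,\ z\in U_\eps(C'')\bigr).
\end{equation}
Consider $G=(g_r\circ\mathbf z,\,g_{pr}\circ\mathbf z)$ in
$(K_r\times K_{pr})\{u\}$. For small $u\in\Zp^e$, its value is
$F(\mathbf z(u))\in B_I(C)$. Its image in the cokernel of \eqref{eq:gauss} is
a convergent series with coefficients in a $\Qp$-Banach space that vanishes
near $0$ in $\Zp^e$. This image is zero, so $G\in B_I(C)\{u\}$. Put
$g=G\circ\mathbf u$. Since $\mathbf z\circ\mathbf u$ is the identity, the
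image of $g$ in $K_r\{z\}$ is $g_r$.

Shrink $\eps$ so that $g$ converges on $U_\eps$, and let
$z\in U_\eps(C')$. The valued fields
$(\operatorname{Frac}B_I(C'),|\cdot|_r)$ and $K_r$ embed, over
$\operatorname{Frac}B_I(C)$, in a common complete algebraically closed
field. Its tilt $C''$ contains $C'$ and $C_r$, and evaluation at $y_r$ is
injective on $B_I(C')$. By \eqref{eq:atgauss}, this evaluation kills
$F(z)-g(z)$. Thus $F(z)=g(z)$. The same identity over any $R$ follows from
\ref{P:dense}.
\end{proof}

\begin{theorem}\label{thm:main}
Every morphism of germs $F:(\M_Z,s)\to(\M_{Z'},s')$ is induced by a unique
morphism $(Z,s)\to(Z',s')$.
\end{theorem}

\begin{proof}
Choose tubular coordinates for $Z'$ over the same interval, with transition
map $\Phi'$. By Lemma~\ref{lem:basis}, $F$ maps a neighborhood of $s$ into a
coordinate ball for $Z'$. Apply Proposition~\ref{prop:period} to each
coordinate. We obtain a unique tuple $g$ of convergent series with
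$F(z)=g(z)$ on some $U_\eps$, and $g(0)=0$. For small $z\in U_\eps(C)$,
\[
 \varphi(g)(\Phi(z))=\varphi(g)(\varphi(z))=\varphi(F(z))=\Phi'(g(z)).
\]
By Lemma~\ref{lem:family}, $g$ satisfies \eqref{eq:glue}.
\end{proof}

\begin{corollary}\label{cor:liouville}
If every slope of $\N'=s'^*T_{Z'/X}$ is smaller than every slope of $\N$,
then every morphism $(\M_Z,s)\to(\M_{Z'},s')$ is constant.
\end{corollary}

\begin{proof}
Otherwise, by \eqref{eq:glue}, the lowest nonzero homogeneous term of $g$
is a nonzero map $\Sym^k\N\to\N'$ for some $k\ge1$. The slopes of
$\Sym^k\N$ are at least $k$ times the least slope of $\N$, so there is no
such map.
\end{proof}

\section{Linearization and rigidity}\label{sec:applications}

We now deduce the remaining theorems of the introduction. We continue to
assume that all slopes of $\N$ exceed $1$.

\subsection{The linearization criterion}
By \cite{LeBras} and the classification of coherent sheaves on $X$
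\cite{FF}, a Banach--Colmez space is a finite product of sheaves of three
kinds:
\[
 \BC(\OO(\lambda))\ \ (\lambda\ge0),\qquad
 \BC(\OO_{ky})\ \ (k\ge1),\qquad
 \BC(\OO(\lambda)[1])\ \ (\lambda<0).
\]
Here $\OO_{ky}$ is the cyclic torsion sheaf of length $k$ at a classical
point $y$, and the third sheaf is $R\mapsto H^1(X_R,\OO(\lambda))$.

\begin{theorem}\label{thm:linear}
The following are equivalent.
\begin{enumerate}
\item $(\M_Z,s)$ is isomorphic to the germ of some Banach--Colmez space.
\item $(\M_Z,s)\simeq(\BC(\N),0)$.
\item $(Z,s)\simeq(\VV(\N),0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (3) implies (2), and (2) implies (1). Assume (1). After a
translation, $s$ corresponds to $0$. Let $H$ be one of the factors listed
above. Then $(H,0)$ is a retract of $(\M_Z,s)$. It is not a point, since
$p^jh\to0$ for every $h\in H(C)$. Corollary~\ref{cor:liouville} thus excludes
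$H=\BC(\OO(\lambda))$ with $0\le\lambda\le1$.

Suppose that $H$ is of the second or third kind. We claim that for some
$k\ge1$ there is a $\Qp$-linear morphism $\beta:\BC(\OO(k+2))\to H$ that is
neither zero nor injective on $C$-points. For $H=\BC(\OO_{ky})$, use
\[
 0\longrightarrow\OO(2)\xrightarrow{\ t^k\ }\OO(k+2)\longrightarrow
 \OO_{ky}\longrightarrow0 .
\]
For $H=\BC(\OO(\lambda)[1])$, take $k>-\lambda$. The connecting map for
$t^k:\OO(\lambda)\to\OO(\lambda+k)$ is a morphism from a power of
$\BC(\OO_{ky})$ to $H$ that is surjective on $C$-points. Restrict it to a
factor on which it is nonzero, and compose with the preceding map.

Compose $\beta$ with the inclusion $(H,0)\to(\M_Z,s)$. By
Theorem~\ref{thm:main} for $\VV(\OO(k+2))$, the composite is given by a
tuple $g$ of power series in one variable over $B_I(C)$. If $v\ne0$ lies in
the kernel of $\beta$, then $g(p^jv)=0$ for all large $j$. Since $B_I(C)$ is
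a domain, $g=0$. Hence $\beta$ vanishes near $0$. By linearity it vanishes
on all $C$-points, a contradiction.

Therefore $(\M_Z,s)\simeq(\BC(\E),0)$ for a bundle $\E$ whose slopes exceed
$1$. Theorem~\ref{thm:main}, applied to this isomorphism and its inverse,
gives $(Z,s)\simeq(\VV(\E),0)$. The derivative identifies $\N$ with $\E$.
\end{proof}

To test condition (3), we use the classical second order obstruction to
linearizing a neighborhood; compare \cite{Grauert}.

\begin{corollary}\label{cor:grass}
Let $Z$ be a Grassmannian of a vector bundle $\E$. Let $s$ correspond to
$0\to\mathcal K\to\E\to\mathcal Q\to0$, and assume that all slopes of
$\N=\mathcal K^\vee\otimes\mathcal Q$ exceed $1$. Then $(\M_Z,s)$ is
isomorphic to the germ of a Banach--Colmez space if and only if the sequence
splits.

For $d\ge1$, no nonempty open subset of the diamond of maps $X\to\PP^1$ of
degree $d$ is isomorphic to an open subset of a Banach--Colmez space.
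\end{corollary}

\begin{proof}
A splitting identifies $\VV(\N)$ with an open subset of $Z$, by sending a
map $u:\mathcal K\to\mathcal Q$ to its graph.

Conversely, suppose that $(Z,s)\simeq(\VV(\N),0)$. Let $\mathcal I$ be the
ideal of $s$. The sequence of $\OO_X$-modules
\[
 0\longrightarrow\mathcal I^2/\mathcal I^3\longrightarrow
 \mathcal I/\mathcal I^3\longrightarrow\mathcal I/\mathcal I^2
 \longrightarrow0
\]
then splits, so its class in $H^1(X,\Sym^2\N^\vee\otimes\N)$ is zero.
We compute this class. Local splittings of $\E$ differ by a cocycle
$(e_{\alpha\beta})$ with values in
$\mathcal Q^\vee\otimes\mathcal K=\N^\vee$. The corresponding graph
coordinates are related by
\[
 u\longmapsto u(1+e_{\alpha\beta}u)^{-1}=u-ue_{\alpha\beta}u+\cdots .
\]
Up to sign, the class is thus the image of $[e_{\alpha\beta}]$ under
\[
 \iota:\N^\vee\longrightarrow\Sym^2\N^\vee\otimes\N,\qquad
 e\longmapsto(u\mapsto ueu).
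\]
The divergence of the quadratic vector field $u\mapsto ueu$ is the trace of
$h\mapsto heu+ueh$, which equals $\rk(\E)\Tr(eu)$. Hence $\iota$ has a left
inverse. It follows that $[e_{\alpha\beta}]=0$.

A map of degree $d$ to $\PP^1$ is a sequence
$0\to\OO(-d)\to\OO^2\to\OO(d)\to0$. It never splits, and $\N=\OO(2d)$.
A nonempty open subset has a point over some $C'$, and we apply the first
assertion over $C'$.
\end{proof}

\begin{remark}\label{rem:etale}
An \'etale morphism of locally spatial diamonds over $C$ induces an
isomorphism on germs at $C$-points. Indeed, a section over such a point
spreads to a neighborhood by \cite[Proposition~11.23]{ScholzeDiamonds}.
Corollary~\ref{cor:grass} therefore also rules out \'etale local
isomorphisms.
\end{remark}

\subsection{Algebraicity}
The next proof is the slope argument of Bost \cite{Bost} and
Bogomolov--McQuillan \cite{BM}, which goes back to Hartshorne
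\cite{Hartshorne}. It carries over to $X$ without change.

\begin{theorem}\label{thm:algebraic}
Suppose that $Z$ and $Z'$ are the analytifications of smooth
quasi-projective schemes over the schematic curve. Let
$g:(Z,s)\to(Z',s')$ be the germ inducing a given morphism
$(\M_Z,s)\to(\M_{Z'},s')$. Then the graph of $g$ lies in a closed algebraic
subscheme of $Z\times_XZ'$ that is flat over the curve, of relative
dimension $n$.
\end{theorem}

\begin{proof}
Embed $Z\times_XZ'$ in some $\PP^h_X$. Let $\mathcal L$ be the pullback of
the tautological quotient line bundle along $(s,s')$, and put
$e=\deg\mathcal L\ge0$. The forms of degree $k$ that vanish on the graph to
order at least $j$ along $s$ form a saturated subsheaf of
$\Sym^k(\OO_X^{h+1})$. These subsheaves decrease with $j$, so they stabilize.
Let $\E_k$ be the quotient by their intersection.

The bundle $\E_k$ has a finite filtration whose $j$-th graded piece, of rank
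$r_j$ say, embeds in $\Sym^j\N^\vee\otimes\mathcal L^k$. The slopes of the
latter are at most $ke-j$. As $\E_k$ is a quotient of a trivial bundle,
\[
 0\le\deg\E_k\le\sum_jr_j(ke-j).
\]
Hence the indices $j\le2ke$ account for at least half of the rank, and
\[
 \rk\E_k\le2\binom{2ke+n}{n}=O(k^n).
\]
Vector bundles on the adic and schematic curves are equivalent
\cite[Theorem~6.3.12]{KL1}. The graded algebra $\bigoplus_k\E_k$ therefore
defines a flat closed subscheme of relative dimension at most $n$. It
contains the graph. Take the union of its reduced components through the
graph, and intersect with $Z\times_XZ'$.
\end{proof}

\subsection{Bundles of projective lines}

\begin{theorem}\label{thm:projective}
Let $Z=\PP(\E)$ and $Z'=\PP(\E')$, with $\E$ and $\E'$ of rank two, and
suppose that $\deg\N\ge2$. Every isomorphism $(\M_Z,s)\simeq(\M_{Z'},s')$ is
induced by a unique isomorphism of projective bundles $Z\simeq Z'$.
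For $\E=\E'=\OO^2$, it is induced by an element of $\PGL_2(\Qp)$.
\end{theorem}

\begin{proof}
The isomorphism is not constant, so $\deg\N'\ge2$ by
Corollary~\ref{cor:liouville}. By Theorem~\ref{thm:main}, it comes from an
isomorphism $g:(Z,s)\simeq(Z',s')$. Locally on $X$, choose affine fibre
coordinates vanishing along $s$ and $s'$. The Schwarzian derivative
\[
 \Bigl(\frac{g'''}{g'}-\frac32\Bigl(\frac{g''}{g'}\Bigr)^2\Bigr)dz^2
\]
is unchanged by fractional linear substitutions. It is thus a section of
$(\Omega^1_{Z/X})^{\otimes2}$ near $s(X)$. If it were nonzero, its leading
term would be a nonzero global section of $\N^{-k-2}$ for some $k\ge0$.
This line bundle has negative degree, so the Schwarzian vanishes.

In characteristic zero, a series with vanishing Schwarzian is the unique
fractional linear map with the same $2$-jet. These local maps glue to the
required isomorphism. For trivial bundles it is a morphism $X\to\PGL_2$.
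This morphism is constant, because $\PGL_2$ is affine and
$H^0(X,\OO)=\Qp$.
\end{proof}

\begin{remark}
A class $e\in H^1(X,\OO(-2))$ defines an extension
$0\to\OO(-1)\to\E_e\to\OO(1)\to0$, and hence a section $s_e$ of $\PP(\E_e)$
with $\N=\OO(2)$. By Theorem~\ref{thm:projective}, the germs of diamonds at
$s_e$ and $s_{e'}$ are isomorphic exactly when $e'\in\Qp^\times e$.
The $\Qp$-vector space $H^1(X,\OO(-2))$ has infinite dimension. We thus
obtain uncountably many pairwise nonisomorphic cohomologically smooth germs,
all with tangent space $\BC(\OO(2))$.
\end{remark}

\end{document}
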